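\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remarks}[thm]{Remarks}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}\newcommand{\F}{\mathcal F}\newcommand{\CC}{\mathcal C}
\newcommand{\T}{\mathcal T}\newcommand{\D}{\mathbb D}\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}\newcommand{\M}{\mathcal M}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Symp}{\operatorname{Symp}}\newcommand{\Tw}{\operatorname{Tw}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

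\title{Symplectic monodromy of K3 surfaces and stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound the kernel of the symplectic monodromy of a K\"ahler K3 surface in terms of fundamental groups of spaces of stability conditions. As a consequence, Bridgeland's simple-connectedness conjecture in Picard rank 19 implies that, for every K\"ahler class, the fundamental group of the moduli space of compatible complex structures embeds in the symplectic mapping class group. The proofs do not use homological mirror symmetry.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a K3 surface with a K\"ahler form $\omega$ of class $\kappa$. The symplectic mapping class group $\pi_0\Symp(X,\omega)$ is poorly understood. Its main source of elements is monodromy: a loop of complex structures for which $\kappa$ stays K\"ahler determines a symplectomorphism up to isotopy. This paper is concerned with whether any information is lost in the process.

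\subsection*{Monodromy}
Put $\Lambda=H^2(X,\Z)$, and call a vector of square $-2$ a \emph{root}. Classes of Lagrangian surfaces lie in the lattice
\[\N(\kappa)=\{v\in\Lambda: (v,\kappa)=0\}.\]
Let $\D(\kappa)$ be the component, containing the period of $X$, of the space of oriented positive 2-planes in $\kappa^\perp\subset\Lambda\otimes\R$. Let $\D_0(\kappa)$ be the open subset of planes which are orthogonal to no root of $\N(\kappa)$, and let $\Gamma(\kappa)$ be the group of isometries of $\Lambda$ preserving $\kappa$ and $\D(\kappa)$. By the Torelli theorem, the orbifold
\[\M(\kappa)=\D_0(\kappa)/\Gamma(\kappa)\]
is the moduli space of K3 surfaces with K\"ahler class $\kappa$. For integral $\kappa$ it is a moduli space of polarized K3 surfaces. Moser's theorem gives a homomorphism
\[\mu\colon\pi_1^{\rm orb}(\M(\kappa))\longrightarrow\pi_0\Symp(X,\omega).\]
The action on cohomology recovers the projection to $\Gamma(\kappa)$, so the kernel $K(\kappa)$ of $\mu$ is a normal subgroup of $\pi_1(\D_0(\kappa))$.

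\begin{question}\label{question}
Is $\mu$ injective?
\end{question}

Sheridan and Smith \cite{SS} proved that $\mu$ is split injective for certain irrational K\"ahler classes with $\N(\kappa)$ of rank 3. They combined homological mirror symmetry with the theorem of Bayer and Bridgeland recalled below. Smirnov \cite{Sm} and Mu\~noz-Ech\'aniz \cite{ME} used Seiberg--Witten theory to detect the monodromy at the level of abelianizations. The expectation that a general result for projective K3 surfaces should follow from Bridgeland's conjecture is recorded in \cite{KSW}.

\subsection*{Stability conditions}
Let $Y$ be a complex projective K3 surface. Its algebraic Mukai lattice $\N(Y)=U\oplus\operatorname{NS}(Y)$ has signature $(2,\rho(Y))$. Let $\D_0(Y)$ be the standard component of the space of oriented positive 2-planes in $\N(Y)\otimes\R$ which are orthogonal to no root. Bridgeland \cite{Br} constructed a component $\Stab^\dagger(Y)$ of the space of stability conditions on $D(Y)=D^b\operatorname{Coh}(Y)$, and showed that
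\[\Stab^\dagger(Y)/\widetilde{\operatorname{GL}}{}_2^+(\R)\longrightarrow\D_0(Y)\]
is a normal covering. We can thus regard
\[K(Y)=\pi_1(\Stab^\dagger(Y))\]
as a normal subgroup of $\pi_1(\D_0(Y))$. Part of \cite[Conjecture 1.2]{Br} is that $K(Y)$ is trivial. Bayer and Bridgeland \cite[Theorem 1.3]{BB} proved this when $\rho(Y)=1$. Fan, Lee and Li \cite{FLL} have announced a proof in general. They reduce it to a convexity property of mass functions, whose proof is deferred to a sequel.

Suppose we are given a primitive embedding $\N(Y)\subset\N(\kappa)$. The orthogonal complement of $\N(Y)\otimes\R$ in $\kappa^\perp$ is negative definite, so orthogonal projection defines a map
\[p\colon\D_0(\kappa)\longrightarrow\D_0(Y).\]
Here we compose the embedding with $(r,c,s)\mapsto(r,-c,s)$ if this is needed to match orientations. If $\N(Y)=\N(\kappa)$, scaling the complement shows that $p$ is a homotopy equivalence. In general $\D_0(\kappa)$ omits a further locally finite union of complex hypersurfaces, and $p$ is still surjective on fundamental groups.

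\subsection*{Main results}
Our first result compares the two kernels.

\begin{thm}\label{main}
For every K\"ahler class $\kappa$ and every primitive embedding $\N(Y)\subset\N(\kappa)$ one has
\[p_*K(\kappa)\subset K(Y).\]
In particular, if $\N(Y)=\N(\kappa)$, then the kernel of $\mu$ is a subgroup of $\pi_1(\Stab^\dagger(Y))$.
\end{thm}

For $d>0$, fix a K3 surface $Y_d$ of Picard rank 19 with
\[\operatorname{NS}(Y_d)\cong U\oplus E_8(-1)^{\oplus2}\oplus\langle-2d\rangle.\]
This is a mirror of the K3 surfaces of degree $2d$ in the sense of \cite{Do}. These surfaces control Question \ref{question} for all K\"ahler classes, including those which have no algebraic mirror.

\begin{thm}\label{faithful}
Assume that $\Stab^\dagger(Y_d)$ is simply-connected for all $d>0$. Then for every K3 surface $X$ and every K\"ahler form $\omega$ on it, the map
\[\mu\colon\pi_1^{\rm orb}(\M(\kappa))\longrightarrow\pi_0\Symp(X,\omega)\]
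is injective.
\end{thm}

We do not prove the hypothesis of Theorem \ref{faithful}, and so fall short of an unconditional answer to Question \ref{question}. The hypothesis is a special case of the result announced in \cite{FLL}. No other statement in this paper depends on it.

When $\rho(Y)=1$, the group $K(Y)$ is trivial and $\D_0(Y)$ is a disc with infinitely many punctures. Theorem \ref{main} therefore gives:

\begin{cor}
Suppose that $\N(\kappa)$ contains a primitive sublattice $U\oplus\langle 2e\rangle$ with $e>0$, as is the case whenever $\kappa$ is rational. Then the group $\mu(\pi_1(\D_0(\kappa)))$ surjects onto a free group of infinite rank. If $\N(\kappa)\cong U\oplus\langle2e\rangle$, then $\mu$ is injective.
\end{cor}

The proof of Theorem \ref{main} treats special Lagrangian spheres in $X$ as if they were the stable spherical objects of a stability condition. We show that each of them has a Harder--Narasimhan filtration in the Fukaya category with respect to every generic compatible complex structure. The classes, phases and multiplicities in this filtration agree with those of a corresponding object of $D(Y)$. We check this one wall at a time. At a wall only two spheres are involved, and rigidity determines what happens.

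\begin{remarks}
(a) The picture of special Lagrangians as stable objects is due to Thomas, Yau and Joyce \cite{TY,Jo}, and Lemma \ref{vanish}(a) is their phase inequality. See \cite{St} for related work on spheres in K3 surfaces. The counterpart in $D(Y)$ of Proposition \ref{twist} is in \cite[Section 6]{BM2}. The use of Mukai's lemma to confine wall-crossing to two stable objects follows \cite{BB}. Perturbing the cohomology class of a family of symplectic forms, as in Lemma \ref{perturb}, is a device familiar from \cite{Sm}.

(b) We make no claim about the surjectivity of $\mu$, or about the existence of a left inverse.
\end{remarks}

\subsection*{Relation to mirror symmetry}
For integral $\kappa$, Hacking and Keating \cite{HK} identified the Fukaya category of $X$ with the derived category of a K3 surface of Picard rank 19, extending Seidel's theorem for the quartic \cite{Se2}. To apply such an equivalence to Question \ref{question} one must also know what it does to the monodromy, a point raised at the end of \cite[Section 7]{BB}. Our argument bypasses this, since it compares only subcategories generated by two spherical objects.

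\section{Preliminaries}

\subsection*{The universal family}
Consider the pairs $(\kappa,\Omega)\in(\Lambda\otimes\R)\times(\Lambda\otimes\C)$ with
\[(\Omega,\kappa)=(\Omega,\Omega)=0,\qquad(\Omega,\overline\Omega)=2(\kappa,\kappa)>0,\]
for which the positive 3-plane with basis $\kappa,\Re\Omega,\Im\Omega$ has the standard orientation. Those for which this 3-plane is orthogonal to no root form an open subset $\mathcal B$.

By the Torelli theorem, surjectivity of the period map and Yau's theorem, each point of $\mathcal B$ determines a marked K3 surface with a Ricci-flat K\"ahler form of class $\kappa$ and a holomorphic 2-form of class $\Omega$. It is unique up to unique isomorphism. These surfaces form a smooth family over $\mathcal B$, equivariant for changes of marking \cite[Chapter 12]{Be}. We use the symbol $\Omega$ for both the form and its class.

The K\"ahler forms in a given class form a convex set. So $\mu$ can be computed using the Ricci-flat forms, or any other fibrewise K\"ahler forms of class $\kappa$. The group $K(\kappa)$ is unchanged by rescaling $\kappa$.

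\subsection*{The Fukaya category}
Let $\F$ be the derived Fukaya category of $(X,\omega)$ over the algebraically closed Novikov field $\kk\supset\C$, as in \cite{Se2,SS}. It is a Hom-finite triangulated category with an $A_\infty$-enhancement and functorial dualities
\[\Hom^i(E,F)\cong\Hom^{2-i}(F,E)^*.\]
A grading of an oriented Lagrangian $L$ is a function $\phi_L\colon L\to\R$ such that $e^{-i\pi\phi_L}\Omega|_L$ is a positive volume form. We use three standard facts.

\begin{itemize}
\item[(F1)] A graded Lagrangian sphere defines a spherical object of $\F$, which depends only on its graded Lagrangian isotopy class. Reversing the orientation and adding 1 to the grading gives the shift $[1]$.
\item[(F2)] If $L$ and $L'$ are transverse, then $\Hom^*(L,L')$ is the cohomology of a complex generated by the points $x\in L\cap L'$, and
\[\phi_L(x)-\phi_{L'}(x)<\deg x<\phi_L(x)-\phi_{L'}(x)+2.\]
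\item[(F3)] The Dehn twist $\tau_V$ in a Lagrangian sphere $V$ acts on graded Lagrangian spheres as the spherical twist $\Tw_V$. That is, there are exact triangles \cite{Se1,Se2,Oh}
\[\Hom^*(V,L)\otimes V\longrightarrow L\longrightarrow\tau_V(L).\]
\end{itemize}

\subsection*{Rigid objects}
An object $E$ is \emph{rigid} if $\Hom^i(E,E)=0$ for $i<0$ and for $i=1$. The next lemma goes back to Mukai. It is proved in \cite[Section 2]{BB} by an argument which uses only Serre duality, and so applies in both $D(Y)$ and $\F$.

\begin{lemma}\label{mukai}
If $A\to E\to B$ is an exact triangle with $\Hom(A,B)=0$ and $\Hom^1(E,E)=0$, then $\Hom^1(A,A)=\Hom^1(B,B)=0$. In particular, the stable factors of a rigid object, with respect to a stability condition or a stability function on a finite length heart, are spherical.
\end{lemma}

Two stable spherical objects of the same class and phase have Euler pairing 2, and so are isomorphic. We also use two results about $\Stab^\dagger(Y)$.

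\begin{itemize}
\item[(S1)] If $\sigma\in\Stab^\dagger(Y)$ and $\delta$ is a root, there is a $\sigma$-semistable object of class $\delta$ \cite[Theorem 6.8]{BM1}.
\item[(S2)] Two points of $\Stab^\dagger(Y)$ coincide if they have the same central charge and the same semistable spherical objects of each phase \cite{Hu}.
\end{itemize}

\section{Special Lagrangian spheres}\label{sec:spheres}

From now until the last subsection of the paper we assume that $\N(\kappa)=\N(Y)$, and we call this lattice $\N$. Let $\Q$ be the appropriate component of
\[\{\Omega\in\N\otimes\C:(\Omega,\Omega)=0,\ (\Omega,\overline\Omega)=2(\kappa,\kappa)\},\]
and let $\Q_0\subset\Q$ be the complement of the root hyperplanes. It is a circle bundle over $\D_0(Y)$, and embeds in $\mathcal B$. We take $(X,\omega)$ to be the fibre over a base point of $\Q_0$.

Let $\widetilde\Q$ be the universal cover of $\Q_0$. A point $q\in\widetilde\Q$ has a central charge $Z_q=(\Omega_q,-)$, and determines two further things.
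\begin{itemize}
\item[(A)] A Ricci-flat K3 surface $X_q$. Parallel transport identifies it with $(X,\omega)$ as a graded symplectic manifold, uniquely up to isotopy.
\item[(B)] A stability condition $\sigma_q$ with central charge $Z_q$, once we fix a continuous lift $\widetilde\Q\to\Stab^\dagger(Y)$.
\end{itemize}

\subsection*{Stable roots}
Given $\phi\in\R$, hyperk\"ahler rotation turns $X_q$ into a K3 surface $X_{q,\phi}$ with holomorphic 2-form $\Im(e^{-i\pi\phi}\Omega_q)+i\omega$ and K\"ahler form $\Re(e^{-i\pi\phi}\Omega_q)$. Its Picard group is
\[\{v\in\N:Z_q(v)\in\R\, e^{i\pi\phi}\},\]
and its smooth curves are the special Lagrangians of phase $\phi$ in $X_q$. By Riemann--Roch, a root $\delta$ with $Z_q(\delta)\in\R_{>0}e^{i\pi\phi}$ is effective on $X_{q,\phi}$. Its degree is $|Z_q(\delta)|$. Only finitely many roots have degree below a given bound, because $\ker Z_q$ is negative definite.

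\begin{defn}
A root $\delta\in\N$ is \emph{$q$-stable} if there is no root $\delta'$ with $(\delta,\delta')<0$ and $Z_q(\delta')/Z_q(\delta)\in(0,1)$.
\end{defn}

\begin{lemma}\label{stable}
Let $\delta$ be a root with $Z_q(\delta)\in\R_{>0}e^{i\pi\phi}$. The following are equivalent:
\begin{itemize}
\item[(a)] $\delta$ is $q$-stable;
\item[(b)] $\delta$ is the class of a smooth rational curve on $X_{q,\phi}$;
\item[(c)] $\delta$ is the class of a $\sigma_q$-stable object of phase $\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
An effective divisor of class $\delta$ has a component $C$ with $(\delta,C)<0$. Then $C^2<0$, so $C$ is a smooth rational curve. Either $C$ has class $\delta$ or it has smaller degree. Thus (a) implies (b). Conversely, an effective divisor which pairs negatively with an irreducible curve contains it, and so does not have smaller degree.

Now take a semistable object of class $\delta$ and phase $\phi$, using (S1). It has a stable factor $F$ with $(\delta,v(F))<0$. Non-isomorphic stable objects of the same phase pair non-negatively, so $v(F)$ has negative square and is a root. Thus (a) implies (c). Conversely, let $S$ be stable of class $\delta$, and let $\delta'$ be a root with $Z_q(\delta')\in\R_{>0}e^{i\pi\phi}$ and $(\delta,\delta')<0$. Take $F'$ semistable of class $\delta'$ and phase $\phi$. There is a nonzero map between $S$ and $F'$ in one direction or the other. So $S$ is a stable factor of $F'$, and $|Z_q(\delta')|\geq|Z_q(\delta)|$.
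\end{proof}

When these conditions hold, we write
\[S^A_q(\delta,\phi)\in\F,\qquad S^B_q(\delta,\phi)\in D(Y)\]
for the special Lagrangian sphere, graded by the constant $\phi$, and for the stable object. Stability of $\delta$ is an open condition on $q$. Along a path on which $\delta$ stays stable and $\phi$ varies continuously, both objects are constant up to isomorphism. For $S^A$ this follows from (F1), since a smooth rational curve deforms uniquely whenever its class stays of type $(1,1)$.

\begin{lemma}\label{vanish}
Let $S=S^A_q(\delta,\phi)$ and $S'=S^A_q(\delta',\phi')$.
\begin{itemize}
\item[(a)] If $i<\phi-\phi'$, then $\Hom^i(S,S')=0$.
\item[(b)] If $\phi=\phi'$ and $\delta\neq\delta'$, then $\Hom^*(S,S')$ is concentrated in degree 1, where it has dimension $(\delta,\delta')$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), make the spheres transverse by a small Hamiltonian isotopy and apply (F2).

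In (b) the spheres are distinct curves on $X_{q,\phi}$. Near each point of tangency, replace one of them by a small translate in holomorphic coordinates which is transverse to the other. The translate is Lagrangian, so it is the graph of an exact 1-form over a disc. Cutting off a primitive near the boundary of the disc gives a small Hamiltonian perturbation of the whole sphere. Both spheres are now holomorphic near every intersection point. So there are exactly $(\delta,\delta')$ such points, and by (F2) each has degree 1.
\end{proof}

\section{Walls}

For a primitive sublattice $L\subset\N$ of rank 2, the \emph{wall} of $L$ is the set of $q$ such that $Z_q(L)$ lies in a real line. We call $q$ \emph{generic} if it lies on no wall. Every root is stable at a generic point.

\begin{lemma}\label{path}
Any two generic points of $\widetilde\Q$ are joined by a smooth path which is transverse to all walls, and each point of which lies on at most one wall.
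\end{lemma}

\begin{proof}
Discard the countably many loci $Z(v)=0$ with $0\neq v\in\N$, which have real codimension 2. At a remaining point of the wall of $L$, write $Z(L)\subset\R e^{i\pi\phi}$, and let $k$ span the kernel of $Z$ on $L\otimes\R$. The wall is smooth at this point, with conormal vector
\[\dot\Omega\mapsto\Im\big(e^{-i\pi\phi}(\dot\Omega,k)\big).\]
If two different walls had proportional conormal vectors, their lattices would share the line $\R k$. This line would be rational, which we have excluded. So distinct walls meet in codimension 2, and a generic path has the required properties.
\end{proof}

Fix a point $q_0$ which lies on the wall of $L$ and on no other, and a phase $\phi_0$ with $Z_{q_0}(L)\subset\R e^{i\pi\phi_0}$. Call a root $\delta\in L$ \emph{positive} if $Z_{q_0}(\delta)\in\R_{>0}e^{i\pi\phi_0}$.

Distinct $q_0$-stable positive roots pair non-negatively, so none of them lies in the cone spanned by two others. Hence there are at most two. Suppose there are two, $\delta_1$ and $\delta_2$. For $\bullet=A,B$ put
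\[S_i^\bullet=S^\bullet_{q_0}(\delta_i,\phi_0).\]
Let $\T^\bullet$ be the triangulated subcategory generated by these two objects, and let $\CC^\bullet$ be their extension closure. Then $\CC^\bullet$ is the heart of a bounded t-structure on $\T^\bullet$. It has finite length, and its simple objects are $S_1^\bullet$ and $S_2^\bullet$. For $\bullet=A$ this follows from Lemma \ref{vanish}(b). We identify its Grothendieck group with $\Z\delta_1\oplus\Z\delta_2$.

For $q$ near $q_0$ and a $q$-stable positive root $\delta$, we write $S^A_q(\delta)$ for $S^A_q(\delta,\phi)$ with $\phi$ near $\phi_0$.

\subsection*{Going around a hole}
The geometric input to the proof is that the new special Lagrangian spheres near a wall are obtained from the two old ones by twisting.

\begin{prop}\label{twist}
Let $\delta$ be a positive root. Suppose that $q$ is sufficiently close to $q_0$, that $q$ is not on the wall of $L$, and that $\delta$ is $q$-stable. Then $S^A_q(\delta)$ lies in $\T^A$, and its class there is $\pm\delta$.
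\end{prop}

\begin{proof}
We use induction on $|Z_{q_0}(\delta)|$. If $\delta$ is $q_0$-stable there is nothing to prove. Otherwise, by the proof of Lemma \ref{stable}, we can label the $\delta_i$ so that $(\delta,\delta_1)<0$.

Multiplying $\Omega$ by a scalar of modulus 1 only changes gradings. So we may assume that $\phi_0=0$ and that $Z_q(\delta)$ is real. Write $\Omega_{q_0}=\xi_0+iW_0$ and $W=\Im\Omega_q$. Then $(W,\delta)=0$, and $(W,\delta_1)\neq0$ since $q$ is not on the wall.

\smallskip
\emph{Step 1: a path to a hole.}
Let $r$ be the reflection in $\delta_1$. For $0\leq s\leq2$, let $\xi_s$ be the positive multiple of
\[\xi_0+\tfrac s2(\xi_0,\delta_1)\,\delta_1\]
which has square $(\kappa,\kappa)$. Then $r\xi_s=\xi_{2-s}$. For $s\leq 1$, the class $\xi_s$ is positive on every irreducible curve of $X_{q_0,0}$, with the single exception $(\xi_1,\delta_1)=0$. Hence $\xi_s+iW_0$ lies in $\Q_0$ for $s<1$, and the only roots orthogonal to $\xi_1+iW_0$ are $\pm\delta_1$.

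The root $\delta'=r\delta$ satisfies $(\delta',\xi_1)=(\delta,\xi_1)>0$, so it is positive. It has smaller degree than $\delta$, because $(\delta,\delta_1)<0$.

Choose a small $r$-invariant ball $B\subset\Q$ about $\xi_1+iW_0$. We may assume that $B$ meets no other root hyperplane, and that $\delta_1$ is stable on $B\setminus\delta_1^\perp$. Fix $\epsilon>0$ such that $\xi_s+iW_0\in B$ for $|s-1|\leq\epsilon$.

Let $\xi_s(W)$ be the orthogonal projection of $\xi_s$ to $W^\perp$, rescaled to have square $(\kappa,\kappa)$. For $q$ close to $q_0$ the path
\[\gamma_W(s)=\xi_s(W)+iW,\qquad0\leq s\leq1+\epsilon,\]
lies in $\Q_0$. Indeed, it misses $\delta_1^\perp$ because $(W,\delta_1)\neq0$. Its initial point is joined to $q$ by a short path with the same imaginary part.

\smallskip
\emph{Step 2: transporting the sphere.}
Along a path in $\Q_0$ with constant imaginary part $W$, the rotated surface of phase 0 has constant period $W+i\kappa$. Its K\"ahler class moves without becoming orthogonal to a root of its Picard group, and so stays in the K\"ahler cone of one complex surface. The family along the path can therefore be obtained by varying the Ricci-flat metric on this fixed complex surface. In this trivialization the form $\omega$ and all holomorphic curves are constant.

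It follows that transport along $\gamma_W$ takes $S^A_q(\delta)$ to the special Lagrangian sphere of class $\delta$ at the point $e=\gamma_W(1+\epsilon)$. Changing the marking by $r$ identifies the fibre at $e$ with the fibre at
\[re=\gamma_{rW}(1-\epsilon),\]
and identifies this sphere with one of class $\delta'$. Now transport back along $\gamma_{rW}$ to $q'=\gamma_{rW}(0)$. The point $q'$ tends to $q_0$ as $q$ does. It is not on the wall of $L$, and $\delta'$ is $q'$-stable by Lemma \ref{stable}. We conclude that
\begin{equation}\label{eq:tau}
\tau\big(S^A_q(\delta)\big)\cong S^A_{q'}(\delta'),
\end{equation}
where $\tau$ is the graded monodromy of the following loop in $\Q_0/\langle r\rangle$: follow $\xi_s+iW_0$ from $q_0$ into $B$, make half a turn around $\delta_1^\perp$, and return.

\smallskip
\emph{Step 3: identifying $\tau$.}
At the centre of $B$, the class $\kappa$ is an ample real class on a K3 surface with a single node. It is a positive combination of integral ample classes in $\N^\perp$, and these remain algebraic over $B$. They define a projective family over $B/\langle r\rangle$. Over a disc transverse to the image of $\delta_1^\perp$, with coordinate $Z(\delta_1)^2$, this family is the versal smoothing of the node \cite{BR}. Use the corresponding combination of Fubini--Study forms to compute the monodromy. The symplectic Picard--Lefschetz theorem \cite[Section 1]{Se1} shows that $\tau=\tau_V^{\pm1}$, up to an even shift, for some Lagrangian sphere $V$.

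The root $\delta_1$ stays stable along our loop, and its phase changes by $\pm1$. Hence $\tau_V(S_1^A)\cong S_1^A[k]$ with $k$ odd. Since $\Hom^k(S_1^A,S_1^A)=0$, the triangle in (F3) shows that $S_1^A$ is a direct summand of a sum of shifts of $V$. Thus $V$ is isomorphic in $\F$ to a shift of $S_1^A$.

By \eqref{eq:tau} and (F3), the object $S^A_q(\delta)$ is therefore a shift of $\Tw_{S_1^A}^{\mp1}S^A_{q'}(\delta')$. The twist preserves $\T^A$ and acts on classes by $r$, so the result follows by induction.
\end{proof}

\subsection*{Stability of the new spheres}
For $q$ near $q_0$ and off the wall, $Z_q$ is a stability function on $\CC^\bullet$, after rotating the plane. Which objects are stable depends only on which of $\delta_1$, $\delta_2$ has the larger phase. Semistable objects of the same phase have proportional classes.

\begin{prop}\label{newstable}
Let $\delta$ be a positive root. If $q$ is generic and sufficiently close to $q_0$, then $S^A_q(\delta)$ is the unique $Z_q$-stable object of $\CC^A$ of class $\delta$.
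\end{prop}

\begin{proof}
Put $S=S^A_q(\delta)$. We have $S_i^A\cong S_q^A(\delta_i)$, and the phases of these three spheres differ by less than 1. By Lemma \ref{vanish}(a), there are no maps of negative degree between $S$ and $S_i^A$ in either direction. Since $S\in\T^A$, it follows that $S\in\CC^A$. Its class is then $\delta$ rather than $-\delta$.

We prove stability by induction on the degree of $\delta$. If $S$ is not stable, then it is not semistable, since $\delta$ is primitive. So it has a stable factor $F\subset S$ of strictly larger phase. By Lemma \ref{mukai}, the class $\delta''$ of $F$ is a positive root, and it has smaller degree than $\delta$. By induction $F\cong S^A_q(\delta'')$. The inclusion $F\subset S$ now contradicts Lemma \ref{vanish}(a).
\end{proof}

\section{Crossing a wall}

We keep the notation of the previous section. Let $Z_-$ and $Z_+$ be stability functions coming from the two sides of the wall. By Lemma \ref{mukai}, every Harder--Narasimhan (HN) factor of a rigid object of $\CC^\bullet$ has the form $S^{\oplus n}$ with $S$ stable and spherical. We call the list of classes and multiplicities the \emph{type} of the object.

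\begin{lemma}\label{unique}
Two rigid objects of $\CC^\bullet$ of the same $Z_-$-type are isomorphic. This remains true after extending scalars to a larger algebraically closed field.
\end{lemma}

\begin{proof}
We use induction on the number of HN factors. If there is only one, the claim follows from the uniqueness of stable spherical objects of a given class. Otherwise, by Lemma \ref{mukai} and induction, both objects are extensions
\[0\to E_1\to M\to E_2\to0\]
of the same pair of rigid objects, with $\Hom(E_1,E_2)=0$. Let $\zeta\in\Hom^1(E_2,E_1)$ be the class of such an extension with $M$ rigid.

Any $\eta\in\Hom^1(E_2,E_1)$ maps to zero in $\Hom^1(M,M)$. So its image in $\Hom^1(M,E_1)$ comes from an element $b\in\Hom(M,E_2)=\End(E_2)$. Then $\eta-\zeta b=a\zeta$ for some $a\in\End(E_1)$. This shows that the orbit of $\zeta$ under $\Aut(E_1)\times\Aut(E_2)$ is open. A vector space contains at most one open orbit.
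\end{proof}

\begin{prop}\label{cross}
Let $M^A\in\CC^A$ and $M^B\in\CC^B$ be rigid. If they have the same $Z_-$-type, then they have the same $Z_+$-type.
\end{prop}

\begin{proof}
By Lemma \ref{vanish}(b) and Serre duality, the graded algebra
\[H=\Hom^*(S_1^A\oplus S_2^A,\ S_1^A\oplus S_2^A)\]
is determined by the integer $(\delta_1,\delta_2)$. It is obtained from the corresponding algebra for $S_1^B\oplus S_2^B$ by extending scalars to $\kk$. The derived endomorphism algebra of $S_1^B\oplus S_2^B$ is formal, since this holds for any collection of distinct stable objects of the same phase on a K3 surface \cite{Da}. We do not need formality in $\F$, and deform to the formal case instead.

Let $(m_n)_{n\geq2}$ be a minimal $A_\infty$-structure on $H$ coming from $\F$. The operations $t^{n-2}m_n$ define an $A_\infty$-category with two objects over $R=\kk[[t]]$. Consider twisted complexes over it. Their morphism complexes are finite complexes of finitely generated free $R$-modules, and commute with base change. The special fibre is $\T^B$ with scalars extended to $\kk$. Rescaling the graded pieces of $H$ by powers of $t$ identifies the geometric generic fibre with $\T^A$, with scalars extended to the algebraic closure $\kk'$ of $\kk((t))$.

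\smallskip
\emph{Step 1: every spherical object $F$ of the special heart lifts to $R$.}
This is clear for the simple objects, which we now call $S_1$ and $S_2$. For any other $F$, choose $i$ with $(v(F),\delta_i)<0$. Then $S_i$ is a subobject or a quotient of $F$. It is not both, since $\End(F)=\kk$. In the first case $\Tw_{S_i}F$ lies in the heart, and in the second $\Tw_{S_i}^{-1}F$ does. This object has class $v(F)+(v(F),\delta_i)\delta_i$, so it is shorter than $F$, and lifts by induction. Twisting back over $R$ gives a lift of $F$.

\smallskip
\emph{Step 2: HN filtrations lift.}
Suppose that $E_1$ and $E_2$ have been lifted, and that $\Hom(E_1,E_2)=0$ on the special fibre. Then $\Hom^2(E_2,E_1)=0$ there, so by base change every class in $\Hom^1(E_2,E_1)$ lifts. Apply this repeatedly to the two HN filtrations of $M^B\otimes\kk$, lifting the factors by Step 1. We obtain two lifts $M_-$ and $M_+$, where $M_\pm$ is filtered by lifts of the $Z_\pm$-stable factors.

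\smallskip
\emph{Step 3: comparison.}
The complex of morphisms from $M_-$ to $M_+$ has vanishing $H^1$ on the special fibre, because $M^B$ is rigid. So the identity lifts, and gives an isomorphism $M_-\cong M_+$.

A minimal twisted complex over $R$ whose special fibre lies in the heart involves only unshifted copies of $S_1$ and $S_2$. It is thus a flat family of quiver representations, and stability is open in such a family. Hence the geometric generic fibre $M'$ of $M_\pm$ has the same $Z_-$-type and the same $Z_+$-type as $M^B$. It is rigid by semicontinuity. Lemma \ref{unique} now gives $M'\cong M^A\otimes\kk'$. Types are unchanged by extension of scalars, and the result follows.
\end{proof}

\section{Conclusion of the proof}

\subsection*{Matching filtrations}
We say that objects $E^A\in\F$ and $E^B\in D(Y)$ \emph{match at $q$} if there are $q$-stable roots $\alpha_j$, phases $\phi_1>\dots>\phi_l$ and integers $n_j>0$ such that, for $\bullet=A,B$, the object $E^\bullet$ has a filtration with successive factors
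\[S^\bullet_q(\alpha_1,\phi_1)^{\oplus n_1},\ \dots,\ S^\bullet_q(\alpha_l,\phi_l)^{\oplus n_l}.\]
For $E^B$ this is necessarily the HN filtration with respect to $\sigma_q$.

\begin{prop}\label{match}
If spherical objects $E^A$ and $E^B$ match at one generic point of $\widetilde\Q$, then they match at every generic point.
\end{prop}

\begin{proof}
Join the two points by a path as in Lemma \ref{path}. Generic points are dense in it. The mass of $E^B$ is bounded along the path, so by the support property only finitely many roots occur as classes of its stable factors. Call a point of the path \emph{special} if it lies on the wall of a lattice containing two linearly independent roots from this finite set. There are finitely many special points.

Between consecutive special points, each HN factor of $E^B$ is a power of one stable spherical object, and the HN filtration is constant. The corresponding objects of $\F$ are constant too. So if $E^A$ and $E^B$ match at one point of such an interval, they match on all of it.

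Let $q_0$ be a special point, and let $q_-$ and $q_+$ be generic points of the path very close to it on either side. Suppose that the objects match at $q_-$. Collect together the factors whose phases have the same limit at $q_0$. For $E^B$ this gives the HN filtration at $q_0$. If only one positive root is $q_0$-stable, no factors are collected or destabilized, and there is nothing to prove. Otherwise we are in the situation of the last two sections.

The factors whose limiting phase is not in $\phi_0+\Z$ are unaffected by the wall. For the limiting phase $\phi_0+k$ we obtain factors $M^A[k]$ and $M^B[k]$. The object $M^B$ lies in $\CC^B$, since its stable factors at $q_0$ are spherical. Its HN filtrations at $q_\pm$ are its HN filtrations in $\CC^B$ with respect to $Z_{q_\pm}$ \cite[Section 2]{BB}. By Proposition \ref{newstable}, the object $M^A$ lies in $\CC^A$ and has the same $Z_{q_-}$-type as $M^B$.

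In both collected filtrations there are no nonzero maps from earlier factors to later ones. In $\F$ this follows from Lemma \ref{vanish}(a) at $q_0$. So $M^A$ and $M^B$ are rigid by Lemma \ref{mukai}, and Proposition \ref{cross} shows that they have the same $Z_{q_+}$-type. Now refine the collected filtrations using $Z_{q_+}$. By Proposition \ref{newstable}, the new factors in $\F$ are powers of special Lagrangian spheres for $q_+$. Thus the objects match at $q_+$.
\end{proof}

We can now describe exactly which loops act trivially on special Lagrangian spheres in the Fukaya category.

\begin{thm}\label{floer}
Let $q\in\widetilde\Q$ be generic, and let $q'$ be its image under a deck transformation. Then $\sigma_{q'}=\sigma_q$ if and only if
\[S^A_{q'}(\delta,\phi)\cong S^A_q(\delta,\phi)\]
for every root $\delta$ and every $\phi$ with $Z_q(\delta)\in\R_{>0}e^{i\pi\phi}$.
\end{thm}

\begin{proof}
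Put $E^\bullet=S^\bullet_q(\delta,\phi)$. These objects match at $q$, and hence at $q'$. If $\sigma_{q'}=\sigma_q$, then the filtration of $E^B$ at $q'$ has the single factor $S^B_{q'}(\delta,\phi)$. So $E^A\cong S^A_{q'}(\delta,\phi)$.

Conversely, suppose that $E^A\cong S^A_{q'}(\delta,\phi)$, and consider the matching filtrations at $q'$, with phases $\phi_1>\dots>\phi_l$. In $\F$ there are no maps of degree $\leq0$ from earlier factors to later ones. So the map from the first factor to $E^A$ is nonzero, as is the map from $E^A$ to the last factor. Lemma \ref{vanish}(a) gives $\phi_1\leq\phi\leq\phi_l$. Hence $l=1$, and $E^B$ is $\sigma_{q'}$-semistable of phase $\phi$.

Since $q$ is generic, every $\sigma_q$-semistable spherical object is of the form $S^B_q(\delta,\phi)$. The same argument applies with $q$ and $q'$ exchanged, so $\sigma_q=\sigma_{q'}$ by (S2).
\end{proof}

\begin{cor}\label{equal}
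Theorem \ref{main} holds when $\N(Y)=\N(\kappa)$.
\end{cor}

\begin{proof}
Represent an element of $K(\kappa)$ by a loop in the deformation retract $\D_0(Y)\subset\D_0(\kappa)$, and lift it to a loop in $\Q_0$. Its graded monodromy is isotopic to an even shift. A fibre of $\Q_0\to\D_0(Y)$ has graded monodromy $[\pm2]$, so we can choose the lift to have trivial graded monodromy. The corresponding deck transformation satisfies the condition of Theorem \ref{floer}. Hence the loop lifts to a loop in $\Stab^\dagger(Y)$.
\end{proof}

\subsection*{Varying the K\"ahler class}
We now return to an arbitrary K\"ahler class $\kappa$. For $\kappa'$ near $\kappa$ and of the same square, let $g_{\kappa'}$ be the reflection in $\kappa+\kappa'$ followed by the reflection in $\kappa'$. This isometry of $\Lambda\otimes\R$ takes $\kappa$ to $\kappa'$, and fixes every vector orthogonal to both. It tends to the identity as $\kappa'\to\kappa$.

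\begin{lemma}\label{perturb}
Let $\gamma$ be a smooth loop in $\D_0(\kappa)$ whose class lies in $K(\kappa)$. For all $\kappa'$ sufficiently close to $\kappa$, the loop $g_{\kappa'}\gamma$ lies in $\D_0(\kappa')$, and its class lies in $K(\kappa')$.
\end{lemma}

\begin{proof}
Lift $\gamma$ to a loop $(\kappa,\Omega_s)$ in $\mathcal B$. Since $\mathcal B$ is open and the circle is compact, the points $(\kappa',g_{\kappa'}\Omega_s)$ lie in $\mathcal B$ for all $\kappa'$ in a small ball $B'$ about $\kappa$. We obtain a smooth family of K\"ahler K3 surfaces over $S^1\times B'$.

By assumption this family has a symplectic trivialization over $S^1\times\{\kappa\}$. Extend it to a smooth trivialization over $S^1\times B'$. The K\"ahler forms become closed forms $\omega_{s,\kappa'}$ on $X$ of class $\kappa'$, with $\omega_{s,\kappa}=\omega$.

Choose a convex $C^0$-neighbourhood of $\omega$ consisting of nondegenerate forms. For $\kappa'$ close to $\kappa$, the loop $s\mapsto\omega_{s,\kappa'}$ lies in this neighbourhood. It therefore contracts linearly through symplectic forms of class $\kappa'$, and its monodromy is trivial by Moser's theorem.
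\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma$ represent an element of $K(\kappa)$. Choose $\kappa'$ as in Lemma \ref{perturb}, and very general subject to being orthogonal to $\N(Y)$. Since $\N(Y)$ is primitive, $\N(\kappa')=\N(Y)$. The isometry $g_{\kappa'}$ fixes $\N(Y)$ pointwise, so $\gamma$ and $g_{\kappa'}\gamma$ have the same projection to $\D_0(Y)$. Its class lies in $K(Y)$ by Corollary \ref{equal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{faithful}]
Let $\gamma$ represent an element of $K(\kappa)$. The subspace $\N(\kappa)^\perp\subset\Lambda\otimes\R$ is rational and contains $\kappa$. So we can choose $\kappa'$ as in Lemma \ref{perturb} to be a positive multiple of a primitive integral class $h\in\N(\kappa)^\perp$. If $(h,h)=2d$, then
\[\N(\kappa')=h^\perp\cong U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus\langle-2d\rangle\cong\N(Y_d).\]
By Corollary \ref{equal} and the hypothesis, $K(\kappa')$ is trivial. Hence $g_{\kappa'}\gamma$ bounds a disc in $\D_0(\kappa')$.

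Every root of $\N(\kappa)$ is a root of $\N(\kappa')$ and is fixed by $g_{\kappa'}$. So $g_{\kappa'}^{-1}$ maps $\D_0(\kappa')$ into $\D_0(\kappa)$. The image of the disc is a null-homotopy of $\gamma$, and so $K(\kappa)$ is trivial.
\end{proof}

\end{document}
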